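\documentclass[12pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{tikz}

\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}[theo]{Lemma}

\newcommand{\SL}{{\rm SL}}
\newcommand{\GL}{{\rm GL}}
\newcommand{\PSL}{{\rm PSL}}

\begin{document}

\title{Values of words in alternating and special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Shalev has conjectured that a word $w$ which is not a proper power is surjective on all alternating groups of large degree, and on all finite simple groups of Lie type of large rank. By inserting blocks into coset diagrams, as in Jones's construction of maps with a single face, we show that every element of $A_n$ whose order exceeds a constant depending only on $w$ is a value of $w$. A weighted version of the construction shows that for large $n$, over any field $K$, so is every element of $\SL_n(K)$ whose minimal polynomial has degree at least $(1-\delta)n$, where $\delta=\delta(w)>0$. Thus $w$ is almost surjective on $A_n$ and on $\PSL_n(q)$ as $n\to\infty$, uniformly in $q$. We also deduce the conjectured lower bound $|w(A_n)|\ge |A_n|/n$ for every nontrivial word and all large $n$.
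\end{abstract}

\maketitle


\section{Introduction}\label{intro}

An element $w$ of a free group $F$ of rank $d$ induces a word map $G^d\to G$ on each group $G$, with image denoted by $w(G)$. Ore~\cite{Ore} showed that the commutator word is surjective on $A_n$ for $n\ge 5$, and Borel~\cite{Bor} that every $w\ne 1$ is dominant on each connected semisimple algebraic group. A proper power cannot be surjective on all large finite simple groups, and Jambor, Liebeck and O'Brien~\cite{JLO} found further words which fail to be surjective on infinitely many groups $\PSL_2(q)$. Two conjectures of Shalev~\cite{Sha} (see also~\cite{BGK}) describe what should happen when $G$ is $A_n$ or a finite simple group of Lie type of rank $n$. The first is that $|w(G)|\ge c|G|/n$ for each $w\ne 1$ and all sufficiently large $G$, where $c>0$ is an absolute constant. The second is that if $w$ is not a proper power then $w(G)=G$ for all sufficiently large $n$.

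The closest earlier results known to us are the following. Improving on~\cite{Lar}, Larsen and Shalev~\cite{LS} proved the first conjecture for the groups of Lie type other than the linear and unitary groups; for the alternating groups they obtained $|w(A_n)|\ge n^{-29/9-\varepsilon}|A_n|$. Schneider and Thom~\cite{ST} showed that each element of a symmetric or classical group of degree $n$ is within distance $o(n)$ of a value of $w$, in the Hamming or rank metric. These results do not show that $w(A_n)$ has positive density, or that it contains an $n$-cycle for all large odd $n$.

In a coset diagram for $F$ the cycles of $w$ play the part of the faces of a map. Jones~\cite{Jon} used this point of view for the parabolic generator $Z$ of a triangle group $C_p*C_q$. Generalising B.~H.~Neumann's subgroups~\cite{Neu} of the modular group, he made $Z$ act as a single infinite cycle by stringing together standard blocks to form a map with one face, and he inserted further blocks to adjust distances along that face. We will apply the same method to an arbitrary word, and to finite diagrams:

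\begin{theo}\label{alt}
If $w$ is not a proper power, there is a constant $C=C(w)$ such that, for all $n$, every element of $A_n$ with a cycle of length at least $C$ lies in $w(A_n)$.
\end{theo}

Equivalently, $w(A_n)$ contains every element of sufficiently large order. By attaching matrices to the edges of the diagrams we obtain a linear analogue:

\begin{theo}\label{lin}
If $w$ is not a proper power, there are constants $\delta=\delta(w)>0$ and $n_0=n_0(w)$ such that, for every field $K$ and all $n\ge n_0$, every element of $\SL_n(K)$ whose minimal polynomial has degree at least $(1-\delta)n$ lies in $w(\SL_n(K))$.
\end{theo}

These theorems determine the image of every nontrivial word, up to a very small error:

\begin{cor}\label{almost}
Let $w=v^k$, where $k\ge 1$ and $v$ is not a proper power, and let $C$ and $\delta$ be the constants for $v$. For large $n$, the proportion of elements of $G$ which are $k$-th powers but are not in $w(G)$ is at most $2/\lfloor n/C\rfloor!$ if $G=A_n$, and at most $2q^{-\delta n}$ if $G=\SL_n(q)$ or $\PSL_n(q)$. In particular, if $w$ is not a proper power then $|w(G)|/|G|\to 1$ as $n\to\infty$, uniformly in $q$.
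\end{cor}

\begin{cor}\label{size}
For every $w\ne 1$ we have $n|w(A_n)|/|A_n|\to\infty$ as $n\to\infty$.
\end{cor}

Corollary~\ref{size} settles the first conjecture for the alternating groups, and Corollary~\ref{almost} proves the asymptotic form of the second for the alternating and linear groups. We do not prove exact surjectivity: in $A_n$ the elements of bounded order remain.

The difficulty in passing from maps to general words is that an edge now lies on many faces. Cutting it disturbs all of them, and an inserted piece usually brings unwanted faces of its own. After some preliminaries in \S\ref{diagrams}, we construct in \S\ref{basic} a block which has neither defect. Theorem~\ref{alt} is proved in \S\ref{onetwo} and \S\ref{general}, Theorem~\ref{lin} in \S\ref{linear}, and the corollaries in \S\ref{conseq}.

Several ingredients have been borrowed. Sewing coset diagrams together goes back to Higman and Conder~\cite{Con}, and completing partial diagrams to M.~Hall~\cite{Hal}. Taking a commutator to isolate the overlap of two supports is a classical device in permutation group theory. Quotients $\SL_2(p)$ are used to study word maps in~\cite{Lar, LS}, and monomial matrices in~\cite{ST}. The last step in the proof of Theorem~\ref{lin} is a form of pole placement, as in linear control theory.


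\section{Diagrams, faces and blocks}\label{diagrams}

Groups act on the right, and $[a,b]=aba^{-1}b^{-1}$. Let $w$ be a word which is not a proper power, so that in particular $w\ne 1$. We may take $w$ to be cyclically reduced. Substitute for each generator a commutator $[a_j,b_j]$ of two new generators. The resulting word $w'$ is cyclically reduced, and the substituted subwords begin exactly where a negative letter is followed, cyclically, by a positive one. A rotation fixing $w'$ therefore comes from one fixing $w$, so $w'$ is not a proper power. Its values in $S_n$ and $\GL_n(K)$ are values of $w$ in $A_n$ and $\SL_n(K)$.

Replacing $w$ with $w'$, we may therefore assume until \S\ref{conseq} that
\[w=y_1y_2\cdots y_\ell\in[F,F]\]
is cyclically reduced, is not a proper power, and begins with a generator $y_1=x$. We need only find values of $w$ in $S_n$ and $\GL_n(K)$, up to conjugacy. All values of $w$ in $S_n$ are even. Let $I$ be the set of positions $i$ such that $y_i=x^{\varepsilon_i}$ with $\varepsilon_i=\pm1$, and let $r=|I|$. Both signs occur, so $r\ge 2$. Since no nontrivial element of $F$ is conjugate to its inverse,
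\begin{equation}\label{rot}
\text{the $\ell$ rotations of $w$ are distinct, and none is a rotation of $w^{-1}$.}
\end{equation}

A {\sl diagram\/} is a finite set on which $F$ acts, drawn as a directed graph with edges labelled by the generators. We write $e_\omega$ for the $x$-edge leaving a point $\omega$. A {\sl step\/} is a pair $(e,i)$, where the edge $e$ has the label $y_i^{\pm1}$; it traverses $e$ forwards or backwards as the letter $y_i$ is positive or negative. On reading $w$ cyclically each step has a unique successor and a unique predecessor, and the resulting cycles of steps are the {\sl faces}. They are closed paths without backtracking, and each $x$-edge carries $r$ steps, one for each $i\in I$.

We say that a point $\omega$ {\sl lies on\/} the face containing $(e_\omega,1)$. The points lying on a face form a cycle of $w$, and their number is the {\sl length\/} of the face. A cycle type is {\sl realised\/} if it is the list of face lengths of some diagram. By taking disjoint unions of diagrams we see that a union of realised types is realised.

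A {\sl block\/} of width $m$ is a finite labelled graph which looks like a diagram at each point, except that $m$ of the $x$-edges, the {\sl inputs}, have no initial point, and $m$ others, the {\sl outputs}, have no terminal point. The inputs are numbered $1,\ldots,m$, and so are the outputs. We require that there are no closed cycles of steps, and that each maximal sequence of consecutive steps, called a {\sl strand}, has one end on an input and the other on an output. The strands thus define a permutation $\pi(B)$ of $\{1,\ldots,m\}\times I$ for each block $B$: it sends $(a,i)$ to $(b,j)$ if there is a strand with one end on input $a$ in position $i$, and the other on output $b$ in position $j$. We call this the strand $(a,i)$. It runs from input to output if $\varepsilon_i=1$ and from output to input otherwise, and in either case $\varepsilon_j=\varepsilon_i$. The {\sl size\/} of a block is its number of points.

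Joining the outputs of $B$ to the inputs of a block $B'$ of the same width gives a block $BB'$, with $\pi(BB')=\pi(B)\pi(B')$. We {\sl insert\/} $B$ at distinct $x$-edges $e_1,\ldots,e_m$ of a diagram by deleting these edges, and attaching input $a$ and output $a$ to the initial and terminal points of $e_a$. This gives a new diagram. A face which previously took the step $(e_a,i)$ now runs along a strand, and then continues as though it had taken the step $(e_b,j)$, where $(b,j)$ is the image of $(a,i)$ under $\pi(B)^{\varepsilon_i}$. All faces of the new diagram arise in this way. In particular, faces which use none of the edges $e_a$ are unchanged, and if $\pi(B)=1$ then the others are merely lengthened.


\section{The basic blocks}\label{basic}

We will use the Lov\'asz Local Lemma~\cite[Ch.~5]{AS}: if each of finitely many events has probability at most $P$, and is mutually independent of all but at most $\Delta$ of the others, where ${\rm e}P(\Delta+1)\le 1$, then with positive probability none of them occurs.

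\begin{lemma}\label{onestrand}
There is a block $B$, with an output $b$, such that $(1,1)$ is the only strand joining input $1$ to output $b$.
\end{lemma}

\begin{proof}
For $i\in I$ let $u_i=y_1\cdots y_{i-1}$ or $y_1\cdots y_i$ as $\varepsilon_i=1$ or $-1$, and let $w_i=u_i^{-1}wu_i$. Since $w$ is cyclically reduced, the lengths of the words $u_i$ are distinct mod~$\ell$. By~(\ref{rot}) no two of the $w_i$ are equal or mutually inverse. As they are not proper powers, no two of them commute.

Embed $F$ in $\SL_2(\mathbb Z)$, and let $Q$ be its image in $\SL_2(p)$ for a large prime $p$. Then no two of the $w_i$ commute in $Q$, and the order $N$ of $w$ in $Q$ tends to infinity with $p$. Let $D$ be the diagram for the regular action of $Q$. The step $(e_g,i)$ belongs to the face corresponding to the cycle $gu_i^{-1}\langle w\rangle$, and the edges used by this face in position $i$ are the $N$ edges $e_h$ with $h\in g\langle w_i\rangle$. This has two consequences.

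(a) {\sl The $r$ steps on an $x$-edge belong to distinct faces.} Indeed, if $u_i^{-1}\langle w\rangle=u_j^{-1}\langle w\rangle$ in $Q$ then $w_i=w_j$ in $Q$, so $i=j$.

(b) {\sl Two distinct faces have at most $2r^2$ $x$-edges in common.} A non-scalar $2\times 2$ matrix has a commutative centraliser, so $\langle w_i\rangle\cap\langle w_j\rangle\le\{\pm1\}$ for $i\ne j$. Thus at most two edges are used by the first face in position $i$ and by the second in position $j$.

Now give the faces independent, uniformly random signs. Call an $x$-edge $e$ {\sl good\/} if for each $i\in I$ the face containing $(e,i)$ has sign $\varepsilon_i$. Fix a face $f$, condition on its sign, and choose $i$ so that $\varepsilon_i$ is this sign. By (a) and (b) we can choose, greedily, at least $N/(2r^3)$ of the edges used by $f$ in position $i$, so that no face other than $f$ uses two of them. These edges are good independently, each with probability $2^{1-r}$. Hence for large $N$ the event that $f$ uses fewer than $r^4+2$ good edges has probability at most ${\rm e}^{-cN}$, where $c>0$ depends only on $r$.

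This event depends only on the signs of the faces sharing an $x$-edge with $f$. There are at most $r^2N$ of these, so it is mutually independent of all but at most $r^4N^2$ of the corresponding events for other faces. By the Local Lemma, for large $p$ we can choose the signs so that every face uses at least $r^4+2$ good edges.

Choose a good edge $e$. Let $E$ consist of $e$ and those good edges which are used by at most one of the $r$ faces through $e$. By (b) at most $r^4$ good edges have been discarded, so every face uses at least two edges in $E$. A positive face traverses edges in $E$ only forwards, and a negative face only backwards. Cutting each edge in $E$ into an output and an input therefore gives a block $B$, which we number so that $e$ provides input~$1$.

The strand $(1,1)$ ends at an output $b$, coming from an edge $e'\in E$. We have $e'\ne e$, since the face containing this strand uses $e$ only once and uses another edge in $E$. By (a), any other strand joining input $1$ to output $b$ would belong to a second face through both $e$ and $e'$, against the definition of $E$.
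\end{proof}

Let $\overline B$ be a positive power of $B$ with $\pi(\overline B)=\pi(B)^{-1}$, and define
\[U=B\,\overline B\,B\,\overline B,\]
so that $\pi(U)=1$. As in Figure~\ref{blockU}, let $c_1$ and $c_2$ be the edges of $U$ at input $1$ and output $b$ of its first factor, and let $c_3$ and $c_4$ be the corresponding edges for its third factor. A strand uses $c_1$ if and only if it uses $c_3$, and similarly for $c_2$ and $c_4$. Lemma~\ref{onestrand} therefore gives the following:

\begin{lemma}\label{U}
The strand $(1,1)$ of $U$ runs forwards along $c_1, c_2, c_3, c_4$, in that order. Of these four edges, any other strand uses none, or just $c_1$ and $c_3$, or just $c_2$ and $c_4$, traversing both in the same direction.\qed
\end{lemma}

\begin{figure}[ht]
\begin{center}
\begin{tikzpicture}[scale=0.8]
\foreach \s in {-1,2,5,8,11}
  \foreach \t in {0.3,1,1.7}
    \draw [thick,->] (\s,\t) -- (\s+1,\t);
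\foreach \s in {0,3,6,9}
  \draw [thick] (\s,0) rectangle (\s+2,2);
\node at (1,1) {$B$};
\node at (4,1) {$\overline B$};
\node at (7,1) {$B$};
\node at (10,1) {$\overline B$};
\node at (-0.5,2.05) {$c_1$};
\node at (2.5,-0.05) {$c_2$};
\node at (5.5,2.05) {$c_3$};
\node at (8.5,-0.05) {$c_4$};
\end{tikzpicture}
\end{center}
\caption{The block $U$}
\label{blockU}
\end{figure}

Now place three copies of $U$ side by side, and let $\alpha=(1\,2)$ and $\beta=(2\,3)$. Cut the three copies of each of $c_1, c_2, c_3, c_4$, and rejoin them according to $\alpha, \beta, \alpha^{-1}, \beta^{-1}$ respectively. By Lemma~\ref{U} the three copies of the strand $(1,1)$ are permuted by the $3$-cycle $[\alpha,\beta]$, while every other strand returns to its own copy of $U$. After renumbering we obtain a block $T$ such that
\[\pi(T)\text{ is the $3$-cycle }\big((1,1),(2,1),(3,1)\big).\]
From now on $m$ and $s$ will denote the width and size of $T$.

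Suppose that $T$ is inserted at edges $e_{\omega_1},\ldots,e_{\omega_m}$, where $\omega_1$, $\omega_2$ and $\omega_3$ lie on three distinct faces. Then {\sl these three faces are merged into one, and the other faces are at most lengthened}.

Call a point $\omega$ {\sl private\/} to a face $f$ if $f$ is the only face using $e_\omega$.

\begin{lemma}\label{extend}
Suppose that a face $f$ has $m$ private points. Then by inserting blocks at the $x$-edges leaving these points, and at new edges, we can increase the length of $f$ by any sufficiently large even number, with no other change to the faces.
\end{lemma}

\begin{proof}
Let $T'$ be $T$ with the numbers $1$ and $2$ transposed, so that $\pi(T')=\pi(T)^{-1}$. Inserting $TT'$ or $TTT$ at the given edges lengthens $f$ by $2s$ or $3s$. Alternatively, adjoin two one-point diagrams, and insert $T$ at one of the given edges, the two new $x$-loops, and $m-3$ more of the given edges. This merges the two new faces with $f$, and lengthens $f$ by $s+2$. The given points remain private to $f$, so these operations can be repeated. The result follows since $\gcd(2s,3s,s+2)$ divides $2$.
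\end{proof}


\section{Proof of Theorem~\ref{alt}: one or two long cycles}\label{onetwo}

A {\sl partial diagram\/} is a finite labelled graph in which at most one edge with each label enters each point, and at most one leaves it. It can be completed to a diagram on the same points, since an injection between subsets of a finite set extends to a permutation. Call a partial diagram $Y$ {\sl admissible\/} if each component either is a tree, or has a single circuit, which reads $w^k$ for some $k\ge 1$. Such a circuit is traversed once by a face of length $k$ in any diagram containing $Y$. Let $\tau(Y)$ be the list of these lengths $k$. Taking $Y$ to be a disjoint union of circuits shows that $\tau(Y)$ can be any list, including the empty one.

\begin{prop}\label{one}
Let $Y$ be admissible. For all sufficiently large $L$ such that the cycle type $\tau(Y)\cup(L)$ is even, there is a diagram containing $Y$ whose faces are the circuits of $Y$ and one further face, of length $L$.
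\end{prop}

\begin{proof}
Wherever an incoming or outgoing edge is missing at a point of $Y$, supply one, with a new point at its other end. Do the same to the resulting graph, and continue until $Y$ is surrounded by trees of depth $\ell$. Complete the result to a diagram. Call a face {\sl outer\/} if it is not one of the circuits of $Y$, and call a point $\omega$ {\sl free\/} if $e_\omega$ is not in $Y$. By adjoining $m$ or $m+1$ one-point diagrams we may assume that there are at least $m$ free points, and that the number of outer faces is odd.

We claim that a free point lies on each outer face $f$. If all the edges of $f$ were in $Y$ then $f$ would run round a circuit of $Y$, and by~(\ref{rot}) it would be the face corresponding to that circuit. If none of them is in $Y$, the claim is clear. Otherwise $f$ leaves $Y$ somewhere, and since it cannot backtrack it then takes $\ell$ consecutive steps in the attached trees. One of these is in position $1$, and it starts at a free point.

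As long as there are three outer faces we can therefore merge them, by inserting $T$ at the edges leaving $m$ free points. This leaves $Y$ intact, and free points remain free. Eventually there is just one outer face, and the free points are private to it. Its length has the same parity as $L$, since $w$ acts as an even permutation. Now apply Lemma~\ref{extend}.
\end{proof}

Because cycles of even length must be produced in pairs, we also need to control two faces separately.

\begin{prop}\label{two}
Let $\tau$ be any cycle type. If $L$ and $L'$ are both sufficiently large, and $\tau\cup(L,L')$ is even, then this type is realised.
\end{prop}

\begin{proof}
Using Proposition~\ref{one} with $Y$ empty, fix a diagram $D$ with one face and at least $2m$ points. For $k=1$ or $2$ let $Y_k$ be a disjoint union of circuits with $\tau(Y_k)=\tau\cup(k)$, and fix a diagram $D_k$ containing it as in Proposition~\ref{one}. We take $D_k$ large enough for its outer face $f'$ to have $m$ private points, with their $x$-edges outside $Y_k$. Let $\omega$ lie on the additional face $f$, of length $k$. The steps $(e_\omega,i)$ with $i\ne 1$ all belong to $f'$.

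Form the disjoint union of $D_k$, a one-point diagram and $D$. Insert $T$ at $e_\omega$, at the $x$-loop of the one-point diagram, and at $m-2$ edges of $D$. This merges $f$ with the faces of the other two components, giving a face $f''$. The points of $T$ lying on the strands $(1,i)$ with $i\ne 1$ are added to $f'$, and the rest to $f''$. Thus $f''$ has length $k+c$, where $c$ is independent of $k$. The faces corresponding to $\tau$ are unchanged.

The face $f'$ still has $m$ private points, and the uncut $x$-edges of $D$ provide $m$ for $f''$. Choose $k$ so that $k+c\equiv L$ mod~$2$. Since $w$ is even, the length of $f'$ is then congruent to $L'$ mod~$2$. Now apply Lemma~\ref{extend} to $f''$ and $f'$ in turn.
\end{proof}


\section{Proof of Theorem~\ref{alt}: the general case}\label{general}

Large numbers of short cycles can be removed by means of the following well-known fact.

\begin{lemma}\label{regular}
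For each $k\ge 1$ there is some $r_k\ge 1$ such that the type consisting of $r_k$ cycles of length $k$ is realised.
\end{lemma}

\begin{proof}
Let $p^a$ be a prime power. Since $F$ is residually a finite $p$-group, $w$ has order at least $p^a$ in some finite $p$-quotient of $F$. In the successive quotients of this group by the terms of a chief series, the order of $w$ changes by a factor $1$ or $p$ at each stage, so in one of them it is exactly $p^a$. Taking a direct product over the primes dividing $k$ gives a homomorphism to a finite group in which $w$ has order $k$. The regular representation of this group provides the required diagram.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{alt}]
By Propositions~\ref{one} and~\ref{two} there is a constant $C_0$ such that $(L)$ is realised for all odd $L\ge C_0$, and $(L,L')$ is realised for all even $L, L'\ge C_0$. Let $\mathcal T$ be the finite set of types in which all lengths are less than $C_0$, and each length $k$ occurs fewer than $r_k$ times. Choose $C_1$ so that Proposition~\ref{two} applies to all $\tau\in\mathcal T$ whenever $L, L'\ge C_1$. Then choose an integer $C\ge C_1$ so that Proposition~\ref{one} applies, whenever $L\ge C$, to each of the finitely many types $\tau$ and $\tau\cup(L')$ with $\tau\in\mathcal T$ and $L'<C_1$.

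Let $\sigma\in A_n$ have a cycle of length $L\ge C$. From its other cycles remove all those of odd length at least $C_0$, as many pairs as possible of those of even length at least $C_0$, and as many sets as possible of $r_k$ cycles of length $k$, for each $k<C_0$. Each piece removed is realised, and is therefore even. What remains is an even type $\tau\cup(L)$ or $\tau\cup(L',L)$, with $\tau\in\mathcal T$. This is realised by Proposition~\ref{two} if $L'$ is present and $L'\ge C_1$, and by Proposition~\ref{one} otherwise. Hence the type of $\sigma$ is realised.
\end{proof}


\section{Proof of Theorem~\ref{lin}}\label{linear}

Let $K$ be a field, and let $V$ be the vector space over $K$ with the $n$ points of a diagram as a basis. A {\sl junction\/} is an ordered $M$-tuple of distinct steps, all in the same position, together with a matrix in $\GL_M(K)$. This matrix acts on $V$, transforming the $M$ points at which the steps begin and fixing the others. Given a set of mutually disjoint junctions, define $W=W_1\cdots W_\ell$, where $W_i$ consists of the matrices of the junctions in position $i$, followed by the permutation $y_i$. We need two observations.

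(i) Choose some disjoint $M$-tuples of $x$-edges, each with a matrix $P\in\GL_M(K)$. For each $i\in I$ let the steps in position $i$ on such a tuple form a junction with matrix $P^{\varepsilon_i}$. Then $W$ is a value of $w$ in $\GL(V)$. Indeed, we can let $x$ act by applying the matrices $P$ to the initial points of the chosen edges and then applying the permutation $x$, while the other generators act as permutations.

(ii) A junction can be moved forward to the successors of its steps without changing the conjugacy class of $W$, provided that these belong to no other junction. If instead they form another junction, in the same order, then the two can be combined by multiplying their matrices. This amounts to moving a matrix past a permutation $y_i$, and conjugating $W$ if $i=\ell$.

We also use R.~C.~Thompson's theorem~\cite{Tho} that for $M\ge 3$ and any field $K$, every element of $\SL_M(K)$ is a commutator in $\GL_M(K)$.

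\begin{prop}\label{feedback}
There is a constant $L_0=L_0(w)$ such that each sufficiently large $n$ has a partition $n=k_1+\cdots+k_M$ with the following properties. All parts are at most $2L_0+1$, and at least $n/(L_0+1)-2$ of them are equal to $1$. If $K$ is any field, $g\in\SL_n(K)$, and there are vectors $v_1,\ldots,v_M$ such that
\begin{enumerate}
\item the vectors $v_ag^j$, for $1\le a\le M$ and $0\le j<k_a$, form a basis of $K^n$, and
\item each $v_ag^{k_a}$ is a linear combination of $v_1,\ldots,v_M$,
\end{enumerate}
then $g$ is a value of $w$.
\end{prop}

\begin{proof}
We will place a matrix on one edge from each face of a diagram, and use copies of $U$ to cancel its effect in every position except the first.

Let $X_0$ be the Cayley graph of $F$, and let $X_1$ be the coset graph of $\langle w\rangle$, a circuit reading $w$ with trees attached. In either graph let $\omega$ be the base point, and for $i\in I\setminus\{1\}$ let $\gamma_i$ be the infinite path formed by the step $(e_\omega,i)$ and its successors.

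The path $\gamma_i$ never repeats an edge. To do so it would have to run right round the circuit of $X_1$, so by~(\ref{rot}) it would follow the face of length $1$, whereas that face uses $e_\omega$ only in position $1$. Two of these paths have only finitely many edges in common. Otherwise they would share a terminal segment, with the same positions by~(\ref{rot}), so one would contain the first step of the other and would repeat $e_\omega$.

We can therefore choose $R$ so that, in both graphs, the $R$-th step of $\gamma_i$ in position $1$ is on an edge $e^i$ which belongs neither to the circuit nor to any other $\gamma_j$. Truncate $\gamma_i$ after this step; its number of steps is then the same in $X_0$ and $X_1$. Let $Y_0\subset X_0$ and $Y_1\subset X_1$ be the unions of the truncated paths, together with the circuit in the second case. Both are admissible. We call their base points {\sl marked}.

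Apply Proposition~\ref{one} to $Y=Y_0$ and to $Y=Y_0\sqcup Y_1$. For each marked point and each $i\in I\setminus\{1\}$ insert a copy of $U$, using $e^i$ as the first edge. For the other edges use $x$-edges outside $Y$, all distinct. Since $\pi(U)=1$, this just lengthens the outer face by a fixed amount. Hence there is an odd number $L_0>1$ such that for all odd $L\ge L_0$ we have diagrams of types $(L)$ and $(1,L)$, with one marked point on each face. In them, each path $\gamma_i$ is intact, except that its last step is now the first step of the strand $(1,1)$ in a copy of $U$.

Take $\lfloor n/(L_0+1)\rfloor-1$ copies of the diagram of type $(1,L_0)$. The number of points still required is between $L_0+1$ and $2L_0+1$, and they can be supplied by one more diagram, of type $(L)$ or $(1,L)$. Let $k_1,\ldots,k_M$ be the face lengths of the union, and $\omega_1,\ldots,\omega_M$ the marked points. This partition has the stated numerical properties, and $M\ge 3$ for large $n$.

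Let $A\in\SL_M(K)$, and assign $A$ to the tuple $(e_{\omega_1},\ldots,e_{\omega_M})$. For each $i\in I\setminus\{1\}$ write $A^{-\varepsilon_i}=[P_i,Q_i]$. In the $M$ copies of $U$ associated with $i$, assign $P_i, Q_i, P_i^{-1}, Q_i^{-1}$ to the tuples formed by the copies of $c_1, c_2, c_3, c_4$. By (i) the resulting matrix $W$ is a value of $w$.

Now apply (ii). By Lemma~\ref{U}, the junctions on the copies of any strand of $U$ other than $(1,1)$ cancel in pairs. For $i\ne 1$, the junction on the steps $(e_{\omega_a},i)$ can be moved along the $M$ paths $\gamma_i$, which have equal length and meet no other junction before their last step. Continuing along the strands $(1,1)$, it combines with the four junctions there to give $A^{\varepsilon_i}[P_i,Q_i]=1$. Only the junction on the steps $(e_{\omega_a},1)$ remains. Thus $W$ is conjugate to $\widehat AS$, where $S$ is the permutation induced by $w$ on the diagram, and $\widehat A$ acts as $A$ on the marked points and fixes the others.

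Finally, given $g$ and $v_1,\ldots,v_M$ as in the statement, define $A$ by $v_ag^{k_a}=\sum_bA_{ab}v_b$. If we identify $v_ag^j$ with the point $\omega_aS^{j+1}$ for $0\le j<k_a$, then $g$ becomes $\widehat AS$. Since $S$ is even we have $\det A=\det g=1$, so $g$ is a value of $w$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lin}]
Let $\delta=1/(2L_0+2)$, and let $g\in\SL_n(K)$ have minimal polynomial $f$, of degree $n_1\ge(1-\delta)n$. By the rational canonical form we can write $K^n=V_0\oplus K[t]/(f)$, where $V_0$ is $g$-invariant and $g$ acts on the second summand as multiplication by $t$. We will choose a vector for each part of the partition in Proposition~\ref{feedback}.

There are at least $2\delta n-2$ parts equal to $1$. Assign a basis of $V_0$ to $n-n_1$ of them. If $n$ is large, the number $h$ of those remaining is at least $2L_0+1$. Renumber so that the parts greater than $1$ are $k_1,\ldots,k_z$; each is at most $h$, and their sum is $n_1-h$. Let $s_a=k_1+\cdots+k_{a-1}$ for $1\le a\le z+1$, and assign $v_a=t^{s_a}$ to the part $k_a$ for $a\le z$.

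Each integer from $0$ to $n_1-1$ has the form $s_a+j$ with $0\le j<h$, so
\[f=t^{n_1}+\sum_{j=0}^{h-1}t^jf_j,\]
where each $f_j$ is a linear combination of $t^{s_1},\ldots,t^{s_{z+1}}$. Define polynomials
\[p_0=t^{n_1-h}=t^{s_{z+1}},\qquad p_j=tp_{j-1}+f_{h-j}\quad(1\le j\le h).\]
Then $p_j$ is monic of degree $n_1-h+j$, and $p_h=f$. Assign $p_0,\ldots,p_{h-1}$ to the remaining $h$ parts.

The vectors required in condition (1) of Proposition~\ref{feedback} consist of a basis of $V_0$ and one monic polynomial of each degree less than $n_1$, so that condition holds. For condition (2), note that $t^{k_a}v_a$ is $v_{a+1}$ or $p_0$, and that $tp_{j-1}=p_j-f_{h-j}$, where $p_h=0$ in $K[t]/(f)$ and $f_{h-j}$ is a combination of $v_1,\ldots,v_z$ and $p_0$. Hence $g$ is a value of $w$.
\end{proof}


\section{Consequences and generalisations}\label{conseq}

We now drop the assumptions on $w$ made in \S\ref{diagrams}.

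\begin{proof}[Proof of Corollary~\ref{almost}]
A $k$-th power which is not in $w(G)$ is the $k$-th power of an element outside $v(G)$, so it is sufficient to bound the proportion of such elements.

Let $\rho_n$ be the proportion of elements of $S_n$ with all cycles of length at most $C$. Considering the cycle containing a given point shows that $n\rho_n=\rho_{n-1}+\cdots+\rho_{n-C}$ for $n\ge C$, so $\rho_n\le 1/\lfloor n/C\rfloor!$ by induction. The proportion in $A_n$ is at most $2\rho_n$, and Theorem~\ref{alt} applies to all other elements.

Now let $g$ be a random element of $\SL_n(q)$, and fix a vector $u\ne 0$. Given linearly independent values of $u, ug,\ldots,ug^{j-1}$, where $j<n$, the vector $ug^j$ is uniformly distributed outside the span of $ug,\ldots,ug^{j-1}$. It therefore lies in the span of $u,\ldots,ug^{j-1}$ with probability
\[\frac{q^j-q^{j-1}}{q^n-q^{j-1}}\le q^{j-n}.\]
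Summing over $j<(1-\delta)n$, we see that the hypothesis of Theorem~\ref{lin} fails with probability at most $2q^{-\delta n}$. The result for $\PSL_n(q)$ follows by projection.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{size}]
Write $w=v^k$ as before. A permutation of order coprime to $2k$ is a $k$-th power in $A_n$. By~\cite{BGHP}, for $n\ge 2k$ the proportion of such permutations in $S_n$ is at least $c_kn^{\varphi(2k)/(2k)-1}$, where $c_k>0$ and $\varphi$ is Euler's function. The error in Corollary~\ref{almost} is negligible in comparison with this.
\end{proof}

If $w$ is not a proper power, then applying Theorem~\ref{alt} to an $n$-cycle shows that for every large odd $n$ there is a subgroup $H$ of index $n$ in $F$ with $F=H\langle w\rangle$. These are finite-index counterparts of the Neumann subgroups in~\cite{Jon}.

For such words the Hamming distance $o(n)$ in~\cite{ST} can be replaced with a constant. Take $C$ to be odd and $n\ge C^2$. An element of $A_n$ with no cycle of length at least $C$ has at least $C$ cycles, and multiplying it by a suitable $C$-cycle merges $C$ of them. Thus every element of $A_n$ agrees with a value of $w$ on all but at most $C$ points.

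Theorem~\ref{lin} also sharpens Borel's theorem in large rank. A regular semisimple or regular unipotent element of $\SL_n(\mathbb C)$ has a $k$-th root of the same kind for each $k$, and the minimal polynomial of this root has degree $n$. Hence, for any $w\ne 1$, all these elements are values of $w$ when $n$ is large.

The strands of our blocks are long, so the method needs at least one long face to absorb them. This is why it does not reach the elements of bounded order in $A_n$. The simplest remaining case of Shalev's surjectivity conjecture is the following: if $w$ is not a proper power, must $w(A_n)$ contain a $3$-cycle for some $n$? It would also be interesting to know whether Proposition~\ref{feedback} can be adapted to the unitary, symplectic and orthogonal groups.


\end{document}
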